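# Bernoulli Percolation Dominates the Correlations of Every Ferromagnetic Gaussian Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian fields with nonnegative partial correlations are linked to percolation through a model whose edge intensities depend on the random, unbounded amplitudes of the field. We show that these amplitudes can always be replaced by a constant. Standardize the field to unit variances, let $-J_{uv}$ be the off-diagonal entries of its precision matrix, and open each edge independently with probability $1-e^{-13J_{uv}}$. Then any two sets are connected with probability at least the maximal correlation between the field on them. No assumption is made on degrees, dimension, heat kernels or resistances. The inequality extends the Aizenman–Simon comparison of plane rotors with Ising spins to infinitely many spin components, up to the factor 13. It also gives an analogue, on arbitrary graphs, of Lyons's resistance bound for trees. The proof is an induction that either eliminates a vertex or contracts an edge.

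**Index Terms:** canonical correlation, effective resistance, Gaussian free field, Ising model, M-matrix, percolation, spherical model, star–mesh transformation.

## I. Introduction

Gaussian vectors whose precision matrix has nonpositive off-diagonal entries occur in statistics (*e.g.*, totally positive graphical models [1], [2]), in probability (*e.g.*, free fields and loop soups [3]) and in physics (*e.g.*, the spherical model [4]–[6]). We call them *ferromagnetic*. Their correlations are found by inverting a matrix. Connection probabilities in independent percolation have no such formula, and are particularly hard to bound from below on graphs without symmetry. Three problems illustrate the value of a general inequality between the two.

### A. Motivating Problems

*1) Removing the amplitudes of the free field:* Lupu [3] represented the sign correlations of a Gaussian free field by a percolation model whose edge intensities are proportional to products of field values. These intensities are dependent and unbounded. Duminil-Copin *et al.* [7] compared this model with independent percolation by a multiscale argument. They needed bounded degrees and return probabilities $O(t^{-d/2})$ with $d>4$. Easo, Severo and Tassion [8] later obtained a phase transition on all uniformly transient graphs, by counting cutsets. Neither result says whether a Gaussian comparison needs any geometric hypothesis. Section IV-A shows that it does not.

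*2) Comparing spins on a sphere with Ising spins:* Let $\langle\cdot\rangle_{N,J}$ denote expectation for unit vectors $\sigma_u\in\mathbb R^N$ with weight $\exp(N\sum_{u<v}J_{uv}\,\sigma_u\cdot\sigma_v)$, where $J_{uv}\ge0$. The case $N=1$ is the Ising model. Aizenman and Simon [9] proved

$$\langle\sigma_x\cdot\sigma_y\rangle_{N,J}\le\langle\sigma_x\sigma_y\rangle_{1,J}\tag{1}$$

for $N=2$. Their result and Simon's mean-field bound [10] suggest that (1) holds for all $N$. Conditioning on the absolute values of the coordinates and using Griffiths' inequality gives (1) only with $NJ$ on the right, which says nothing as $N\to\infty$. We treat this limit in Section IV-B.

*3) Bounding connection probabilities by resistances:* On a tree, Lyons [11] bounded the probability of reaching the boundary from below by $1/(1+R)$, for a suitable effective resistance $R$. The ordinary resistance between two vertices gives no such bound. For example, $\ell^2$ parallel paths of length $\ell$ have resistance $1/\ell$, yet connect their ends with probability at most $\ell^2p^\ell$. Section IV-C gives a bound that is valid on every graph.

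General tools do not cover these problems. Disagreement percolation [12] bounds correlations of a Markov field by connection probabilities, but it uses worst-case boundary values, and these are unbounded for a Gaussian field. The second moment method needs random paths with few intersections [13], which must be constructed for each graph.

We describe Gaussian correlations by a self-consistent electrical network and reduce that network one vertex at a time. The ingredients are classical: Doob's transform, the star–mesh transformation and Thomson's principle [14], together with Russo's formula [15]. The idea of deducing percolation from a Gaussian field is due to [7].

Section II states and proves the comparison. Section III examines its sharpness, Section IV takes up the three problems, and Section V discusses what remains open. Longer proofs are in a supplement, whose sections and equations carry the prefix "S".

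## II. Methodology

### A. Background and preliminary development

*1) Ferromagnetic Gaussian vectors:* Let $V$ be finite. A *coupling matrix* $J$ on $V$ is symmetric, with nonnegative entries and zero diagonal. Its edges are the pairs $\{u,v\}$ with $J_{uv}>0$, and we call $J$ connected if this graph is connected.

Let $Y\sim\mathcal N(0,\Sigma)$, where $\Sigma$ is positive definite and $(\Sigma^{-1})_{uv}\le0$ for $u\ne v$. The *standardized couplings* of $Y$ are

$$J_{uv}=-(\Sigma^{-1})_{uv}\sqrt{\Sigma_{uu}\Sigma_{vv}},\qquad u\neq v.\tag{2}$$

They do not change when the coordinates are rescaled, so we assume unit variances. The following standard facts show that every coupling matrix arises in this way (compare [16]). We write $M_U$ for the principal submatrix of $M$ indexed by $U$.

**Proposition 1.** *For every coupling matrix $J$, there is a unique positive definite matrix $G=G(J)$ with unit diagonal such that $M=G^{-1}=D-J$ with $D$ diagonal. It depends smoothly on $J$, and*

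$$D_v=1+\sum_uJ_{vu}G_{uv}\ \ge 1.\tag{3}$$

*For $Y\sim\mathcal N(0,G)$ and $U\subseteq V$, the conditional covariance $M_U^{-1}$ of $Y_U$ given the other coordinates is entrywise nonnegative. So are the regression coefficients of $Y_U$ on those coordinates. If $J$ is connected, all entries of $G$ are positive.*

*Proof.* See Section S1.1. ∎

We call $G(J)$ the *spherical model* with couplings $J$.

*2) The comparison:* Under $\mathbb P_{\beta J}$, each pair $\{u,v\}$ is open independently with probability $1-e^{-\beta J_{uv}}$. We call $\beta J_{uv}$ its *intensity*. Intensities of parallel edges add. The event that an open path joins $A$ to $B$ is written $A\leftrightarrow B$.

Let $\rho(A,B)$ be the first canonical correlation of $Y_A$ and $Y_B$. By [17], it is also the largest correlation between square-integrable functions of $Y_A$ and of $Y_B$.

**Theorem 1.** *Let $Y$ be any ferromagnetic Gaussian vector, with standardized couplings $J$. For all disjoint nonempty $A,B\subseteq V$,*

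$$\rho(A,B)\le\mathbb P_{13J}(A\leftrightarrow B).$$

*In particular, for all $x,o\in V$,*

$$G_{xo}(J)\le\mathbb P_{13J}(x\leftrightarrow o).\tag{4}$$

*3) An electrical description:* Fix a root $o\in V$ and write

$$m_x=G_{xo}(J),\qquad\theta_x=\mathbb P_{13J}(x\leftrightarrow o).$$

Since $MG=I$,

$$D_vm_v=\sum_uJ_{vu}m_u,\qquad v\ne o.\tag{5}$$

Let $w:V\to(0,1]$ satisfy $w_o=1$. Give each edge $\{u,v\}$ the conductance $J_{uv}w_uw_v$, and let $R^w_x$ be the effective resistance between $x$ and $o$. We call $w$ *admissible* if

$$w_x^2\,(1+R_x^w)\le1\qquad\text{for all }x\in V.\tag{6}$$

**Proposition 2.** *If $J$ is connected, then $m$ satisfies (6) with equality, and every admissible $w$ satisfies $w\le m$.*

*Proof.* See Section S1.2. ∎

### B. Two reductions

*1) Eliminating a vertex:* Let $T_v=\sum_uJ_{vu}$. For $v\neq o$, define couplings on $V\setminus\{v\}$ by

$$J'_{uz}=J_{uz}+J_{uv}J_{vz}/D_v,\qquad u\ne z.$$

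The Schur complement formula and the uniqueness in Proposition 1 show that $G(J')$ is the restriction of $G(J)$. So this star–mesh transformation preserves Gaussian correlations. When $D_v$ is large enough, it cannot increase connection probabilities.

**Proposition 3.** *Let $v\ne o$ satisfy $D_v\ge T_v+1/13$. Then*

$$\theta_x\ge\mathbb P_{13J'}(x\leftrightarrow o)\quad\text{for }x\ne v,\qquad\text{and}\qquad D_v\theta_v\ge\sum_uJ_{vu}\theta_u.$$

*Proof.* See Section S1.3. ∎

*2) Contracting an edge:* For an edge $e=\{k,l\}$, form $J/e$ by identifying $k$ with $l$, adding parallel couplings and discarding the loop. Let $m^e_x$ and $\theta^e_x$ be the quantities for $J/e$ that correspond to $m_x$ and $\theta_x$. Write $\partial_e$ for the derivative in $J_{kl}=J_{lk}$.

Since $\theta_x^e$ is the connection probability given that $e$ is open, Russo's formula reads

$$\partial_e\theta_x=13(\theta_x^e-\theta_x).\tag{7}$$

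The main step is a matching inequality for the spherical model. It needs only that the two ends of $e$ have comparable correlations with the root.

**Proposition 4.** *Let $J$ be connected, and let $e=\{k,l\}$ be an edge with $12/13\le m_k/m_l\le13/12$. Then*

$$\partial_em_x\le13(m_x^e-m_x)\qquad\text{for all }x\in V.\tag{8}$$

*Proof.* See Sections S1.4 and S1.5. ∎

### C. Choosing the reduction

At least one of the two reductions is always available.

**Proposition 5.** *Let $J$ be connected with $|V|\ge2$, and let $v$ minimize $m$ on $V\setminus\{o\}$. Either $D_v\ge T_v+1/13$, or $v$ has a neighbor $u$ with $m_v\le m_u\le\frac{13}{12}m_v$.*

*Proof.* Suppose that $D_v<T_v+1/13$. Since $D_v\ge1$, we have $T_v>\frac{12}{13}D_v$. By (5),

$$\sum_uJ_{vu}m_u<\tfrac{13}{12}T_vm_v,$$

so some neighbor $u$ has $m_u<\frac{13}{12}m_v$. Also $m_u\ge m_v$, by the choice of $v$ and because $m_o=1$. ∎

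*Proof of (4).* We use induction on $|V|$, the case $|V|=1$ being trivial. Suppose that (4) fails for some $x$, $o$ and couplings $J^0$. Choose $J$ to maximize the continuous function $m_x-\theta_x$ over the coupling matrices with $0\le J\le J^0$ entrywise. Then $m_x>\theta_x$.

This $J$ is connected. Otherwise $G(J)$ is block diagonal, and either $m_x=0$ or the induction hypothesis applies to the component containing $x$ and $o$. Let $v$ be as in Proposition 5.

Suppose first that $D_v\ge T_v+1/13$. Proposition 3 and the induction hypothesis give $\theta_u\ge G_{uo}(J')=m_u$ for all $u\ne v$. The second part of Proposition 3 and (5) then give $\theta_v\ge m_v$. This contradicts $m_x>\theta_x$.

Otherwise some edge $e$ satisfies the hypothesis of Proposition 4. Its coupling is positive and may be decreased, so maximality gives $\partial_e(m_x-\theta_x)\ge0$. But $m_x^e\le\theta^e_x$ by induction, so (7) and (8) give

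$$\partial_e(m_x-\theta_x)\le13(m_x^e-\theta_x^e)-13(m_x-\theta_x)<0.$$

This is again a contradiction. ∎

### D. Passing from vertices to sets

**Proposition 6.** *Let $J$ be connected, and let $A,B$ be disjoint and nonempty. Contract $B$ to a root $o$ and $A$ to a vertex $*$. The resulting network has an admissible function with $w_*=\rho(A,B)$.*

*Proof.* See Section S1.6. ∎

*Proof of Theorem 1.* The probability of $*\leftrightarrow o$ in the contracted network is $\mathbb P_{13J}(A\leftrightarrow B)$. For connected $J$, the claim therefore follows from Propositions 6 and 2 and from (4). Both sides of the claim are continuous in $J$, so it holds for all $J$. ∎

## III. Evaluations of the bound

### A. The constant

For two vertices with correlation $\varrho$, the standardized coupling is $\varrho/(1-\varrho^2)$. Taking $\varrho=1/3$ shows that any constant replacing 13 is at least $\frac83\log\frac32>1.08$. Theorem 1 is thus optimal up to a universal factor in the intensities. We have not tried to optimize that factor.

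There is no reverse inequality. Since $m\le1$, Proposition 2 and Rayleigh monotonicity give $G_{xo}\le(1+R)^{-1/2}$, where $R$ is the resistance between $x$ and $o$ for the conductances $J$. In boxes of $\mathbb Z^2$ with constant couplings, this tends to zero with the distance, whereas supercritical connection probabilities do not.

### B. Graphs with unbounded resistances

Consider a spherically symmetric tree with root $x$ and $n_j$ vertices at level $j$. Give each edge the coupling $\varrho/(1-\varrho^2)$. The spherical model is then the Gaussian Markov chain with correlation $\varrho$ along each edge. Computing the correlation of $Y_x$ with the average over level $h$, we obtain

$$\mathbb P_{13J}(x\leftrightarrow\text{level }h)\ge\Big(1+\sum_{j=1}^h\frac{1-\varrho^2}{\varrho^{2j}n_j}\Big)^{-1/2}.$$

The bracket is the one in Lyons's bound [11], at parameter $\varrho^2$.

Now take $n_j\ge2^{j/2}$, with arbitrarily long stretches of levels that do not branch. Then no subgraph has uniformly bounded resistances to infinity, yet the bound stays positive for $\varrho>2^{-1/4}$. Percolation on these trees is known from [11]. The example shows that Theorem 1 reaches graphs that a uniform resistance hypothesis excludes.

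### C. Small connection probabilities

Theorem 1 has no additive error, so it remains informative for rare connections. Let $H$ be the adjacency matrix of a finite graph, and let $\lambda>\|H\|$. Put

$$W=\sum_{t\ge0}\lambda^{-t}H^t,\qquad\kappa=\max_xW_{xx}.$$

Write $\tau_p(x,y)$ for the connection probability when each edge is open with probability $p$. For $\Sigma=W$, the couplings (2) are at most $\kappa/\lambda$ on edges and zero elsewhere. The union bound over paths and Theorem 1 give

$$\tau_{1/\lambda}(x,y)\le W_{xy}\le\kappa\,\tau_p(x,y),\qquad p=1-e^{-13\kappa/\lambda}.$$

So the walk-counting bound is accurate at every distance, up to a factor $13\kappa$ in the parameter and a prefactor $\kappa$.

## IV. Applications

### A. Sign clusters of the free field

Let $Y$ have unit variances. Given $Y$, open each edge independently with intensity $2J_{uv}\max(Y_uY_v,0)$. Lupu [3] showed that $x$ and $y$ are then connected with probability $\frac2\pi\arcsin G_{xy}$. Since $\frac2\pi\arcsin t\le t$ on $[0,1]$, Theorem 1 gives

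$$\mathbb P(x\text{ and }y\text{ lie in the same sign cluster})\le\mathbb P_{13J}(x\leftrightarrow y).$$

For two-point connections, the random factor $2\max(Y_uY_v,0)$ may therefore be replaced by 13. This holds on every finite weighted graph and with any masses.

### B. Spins with many components

**Theorem 2.** *For every coupling matrix $J$ and all $x,y$,*

$$\lim_{N\to\infty}\langle\sigma_x\cdot\sigma_y\rangle_{N,J}=G_{xy}(J)\le\mathbb P_{13J}(x\leftrightarrow y)\le\langle\sigma_x\sigma_y\rangle_{1,13J}.$$

*Proof.* The limit is classical [4]–[6], and Section S2 recalls the argument. The first inequality is (4).

The Ising correlation with couplings $K$ is the connection probability in the random-cluster model with $q=2$ and $p_{uv}=1-e^{-2K_{uv}}$. That model dominates independent percolation with parameters $p_{uv}/(2-p_{uv})=\tanh K_{uv}$ [18, Chs. 1 and 3]. Finally, $\tanh K\ge1-e^{-K}$. ∎

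### C. A resistance bound on arbitrary graphs

**Theorem 3.** *Let $J$ be couplings on an infinite, connected, locally finite graph with vertex set $V$. Let $w:V\to(0,1]$, and let $R^w(x,\infty)$ be the resistance from $x$ to infinity for the conductances $J_{uv}w_uw_v$. If*

$$w_x^2\{1+R^w(x,\infty)\}\le1\qquad\text{for all }x,$$

*then $\mathbb P_{13J}(x\leftrightarrow\infty)\ge w_x$ for all $x$.*

*Proof.* Let $\Lambda\ni x$ be finite. Contract its complement to a root and give the root the value 1. No conductance decreases, and each resistance to the root is at most the corresponding resistance to infinity. So $w$ is admissible, and Proposition 2 and (4) give $\mathbb P_{13J}(x\leftrightarrow\Lambda^c)\ge w_x$. Let $\Lambda$ increase to $V$. ∎

Constant functions $w$ recover the theorem of [8] that $p_c<1$ on uniformly transient graphs. For such a graph, the unit-conductance resistances to infinity are bounded by some $R_*$. One then takes all couplings equal to some $\beta>R_*$ and sets $w^2=1-R_*/\beta$. Nonconstant functions remove the need for a uniform bound, because $w$ may be small where the graph is thin.

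## V. Discussion

We have shown that independent percolation dominates the maximal correlations of every ferromagnetic Gaussian field, once the standardized couplings are multiplied by 13. The proof examines the vertex least correlated with the root. Either that vertex can be integrated out without helping percolation, or it has an edge whose contraction gains enough to offset the derivative in its coupling.

For the comparison (1), our result falls short in two ways. It concerns only the limit $N\to\infty$, and its constant is 13 rather than 1. Section III-A shows that the constant 1 cannot be reached through independent percolation with intensities $J$, so a sharp proof would have to use more of the Ising model. For finite $N$, we lack analogues of both the exact star–mesh transformation and Proposition 4. The best constant in Theorem 1, which lies between 1.08 and 13, is also unknown.

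## S1. Supplement to Section II

We use three facts about finite electrical networks [14, Ch. 2].

- Effective resistance is the least energy of a unit flow, and the unit current attains it (Thomson's principle).
- It does not increase when conductances are raised or vertices are identified (Rayleigh monotonicity).
- It satisfies the triangle inequality.

### S1.1 Proof of Proposition 1

On the positive definite correlation matrices, consider

$$F(G)=\tfrac12\log\det G+\sum_{u<v}J_{uv}G_{uv}.\tag{S1}$$

The domain is bounded and convex. The function $F$ has negative definite Hessian and tends to $-\infty$ at the boundary. So it has exactly one stationary point, which is its maximizer. The stationarity equations are $(G^{-1})_{uv}=-J_{uv}$ for $u\ne v$. Smoothness follows from the implicit function theorem.

For $U\subseteq V$, the matrix $Q=D_U^{-1/2}J_UD_U^{-1/2}$ is entrywise nonnegative, and $I-Q$ is positive definite. By the Perron–Frobenius theorem, the spectral radius of $Q$ is less than 1. Hence

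$$M_U^{-1}=D_U^{-1/2}\Big(\sum_{t\ge0}Q^t\Big)D_U^{-1/2}$$

is entrywise nonnegative, and it is positive if $J_U$ is connected. The matrix of regression coefficients is $M_U^{-1}J_{U,V\setminus U}$, which is also nonnegative. Equation (3) is the identity $(MG)_{vv}=1$. ∎

### S1.2 Proof of Proposition 2

Let $U=V\setminus\{o\}$. By (5), the Laplacian for the conductances $J_{uv}m_um_v$, grounded at $o$, is $\operatorname{diag}(m_U)\,M_U\operatorname{diag}(m_U)$. The diagonal entries of its inverse are the resistances to $o$. Since $M_U^{-1}=G_U-m_Um_U^\top$,

$$R^m_x=(1-m_x^2)/m_x^2.$$

This is (6) with equality.

Let $w$ be admissible, and suppose that $t=\max_xw_x/m_x>1$, with the maximum attained at $x$. The conductances for $w$ are at most $t^2$ times those for $m$, so $R^w_x\ge R_x^m/t^2$. Then

$$w_x^2(1+R_x^w)\ge m_x^2(t^2+R_x^m)>1,$$

which contradicts (6). ∎

### S1.3 Proof of Proposition 3

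Put $a_u=13J_{vu}$ and $L=13D_v$. The hypothesis says that $L\ge1+\sum_ua_u$.

Both percolation models contain the edges of intensity $13J_{uz}$ on $V\setminus\{v\}$. The first adds a star at $v$ with intensities $a_u$. The second adds a mesh with intensities $a_ua_z/L$. Condition on the common edges, and let $b$ be the sum of the $a_u$ over the resulting cluster of $o$.

*The first inequality.* If $x$ lies in the cluster of $o$, both conditional probabilities equal 1. Otherwise let $a$ be the sum of the $a_u$ over the cluster of $x$. The star fails to join the two clusters with probability

$$f_{\rm star}=e^{-a}+e^{-b}-e^{-a-b}.$$

For the mesh, merge all remaining clusters into one and raise their total weight to $c=L-1-a-b$. This can only help the connection. Define

$$\omega=\frac{ab}L,\quad\alpha=\frac{ac}L,\quad\gamma=\frac{bc}L,\quad\xi=\frac{a(1+a)}L,\quad\zeta=\frac{b(1+b)}L,$$

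so that $a=\xi+\omega+\alpha$ and $b=\zeta+\omega+\gamma$. The merged mesh is a triangle with intensities $\omega,\alpha,\gamma$. The original mesh therefore fails with probability at least

$$f_{\rm mesh}=e^{-\omega}\big(e^{-\alpha}+e^{-\gamma}-e^{-\alpha-\gamma}\big).$$

Expanding, and then using $e^t-1\ge t$ and $1-e^{-\omega}\le\omega$, we get

$$\begin{aligned}
e^{a+b-\omega}(f_{\rm mesh}-f_{\rm star})
&=(e^\xi-1)(e^\zeta-1)+e^\xi(e^\alpha-1)(e^\zeta-1)\\
&\quad+e^\zeta(e^\gamma-1)(e^\xi-1)-(1-e^{-\omega})\\
&\ge\xi\zeta+\alpha\zeta+\gamma\xi-\omega\\
&=\frac{ab}{L^2}\big\{(1+a)(1+b)+c(2+a+b)-L\big\}.
\end{aligned}$$

The last expression is nonnegative because $L=1+a+b+c$. Averaging over the common edges proves the first inequality.

*The second inequality.* Under the same conditioning, $v\leftrightarrow o$ has probability $1-e^{-b}$. A vertex outside the cluster of $o$ can reach $o$ only through $v$. So the conditional expectation of $\sum_ua_u\mathbf 1\{u\leftrightarrow o\}$ is at most

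$$b+(L-1-b)(1-e^{-b})=be^{-b}+(L-1)(1-e^{-b})\le L(1-e^{-b}).$$

Averaging gives $\sum_ua_u\theta_u\le L\theta_v$. ∎

### S1.4 The derivative in one coupling

Let $J$ be connected, and let $e=\{k,l\}$ be an edge. Orient the edges arbitrarily, and give $f=\{u,v\}$ the resistance $r_f=1/(J_{uv}m_um_v)$. Write $R_x=R^m_x$ and $y_x=m_x^{-2}$, so that $y_x=1+R_x$ by Proposition 2.

For $x\ne o$, let $i^x$ be the unit current from $x$ to $o$, and let $\delta_x$ be its voltage at $k$ minus its voltage at $l$. Define

$$b_x=m_km_l\,\delta_x^2,\qquad P(x,u)=\frac1{y_x}\Big\{\frac12\sum_{f\ni u}r_f(i_f^x)^2+\mathbf 1\{u=o\}\Big\}.$$

The energy of $i^x$ is $R_x$. So $P(x,\cdot)$ is a probability vector on $V$, with $P(x,o)>0$. Finally, put $\eta_x=2\,\partial_e\log m_x$, so that $\eta_o=0$.

**Lemma S1.** *Let $\mu=\max(m_k/m_l,\,m_l/m_k)$. For all $x\ne o$,*

$$\eta_x=\sum_uP(x,u)\eta_u+\frac{b_x}{y_x},\qquad 0\le\eta_x\le2\mu.\tag{S2}$$

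*Proof.* By Thomson's principle, the partial derivative of $R_x$ in $r_f$ is $(i_f^x)^2$. For $f=\{u,v\}$,

$$-\partial_e\log r_f=\tfrac12(\eta_u+\eta_v)+\mathbf 1\{f=e\}/J_{kl}.$$

Also $r_e(i_e^x)^2/J_{kl}=b_x$ and $-\partial_ey_x=y_x\eta_x$. Differentiating $y_x=1+R_x$ now gives the identity in (S2).

Since $b_x\ge0$, $\eta_o=0$ and $P(x,o)>0$, this identity rules out a negative minimum of $\eta$. So $\eta\ge0$.

The root was arbitrary, so every entry of $\partial_eG$ is nonnegative. Put $\varrho=G_{kl}$. By (3), we have $\partial_eD_v\ge0$ for all $v$, and $\partial_eD_k,\partial_eD_l\ge\varrho$. From $\partial_eG=-G(\partial_eM)G$,

$$\partial_em_x\le G_{xk}m_l+G_{xl}m_k-\varrho\,(G_{xk}m_k+G_{xl}m_l).\tag{S3}$$

Let $s_k,s_l\ge0$ be the regression coefficients of $Y_x$ on $(Y_k,Y_l)$. Then $G_{xk}=s_k+\varrho s_l$ and $G_{xl}=\varrho s_k+s_l$. The conditional covariance of $Y_x$ and $Y_o$ given $(Y_k,Y_l)$ is nonnegative, so $m_x\ge s_km_k+s_lm_l$. Hence the right side of (S3) equals

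$$(1-\varrho^2)(s_km_l+s_lm_k)\le\mu\,(s_km_k+s_lm_l)\le\mu\, m_x.$$

This proves $\eta_x\le2\mu$. ∎

### S1.5 Proof of Proposition 4

We construct an admissible function for $J/e$ that is at least $m+\partial_em/13$.

*The candidate.* Here $\mu\le13/12$, so $0\le\eta\le13/6$ by Lemma S1. Let

$$g(t)=\frac t{13}+\frac{t^2}{200}.$$

On $[0,13/6]$ we have $0\le g\le1/5$ and $0\le g'\le1/10$. For $s,t$ in this interval, it follows that

$$g(s)-g(t)-g'(t)(s-t)=\frac{(s-t)^2}{200}\ge\frac12\{g(s)-g(t)\}^2.\tag{S4}$$

Put $\psi_u=g(\eta_u)$ and $w_u=m_u(1-\psi_u)^{-1/2}$, so that $w_o=1$. For $f=\{u,v\}$, write $\bar\psi_f=(\psi_u+\psi_v)/2$. The resistance of $f$ under $w$ is

$$r_f\sqrt{(1-\psi_u)(1-\psi_v)}\le r_f(1-\bar\psi_f).$$

Let $\widetilde R_x$ be the resistance between $x$ and $o$ in this new network after $k$ and $l$ are identified. We claim that

$$1+\widetilde R_x\le y_x(1-\psi_x)=w_x^{-2}.\tag{S5}$$

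This is trivial for $x=o$, so fix $x\ne o$ and write $i=i^x$.

*A test flow.* Let $j$ be the unit current from $k$ to $l$ for the resistances $r_f$, and let $S=\sum_fr_fj_f^2$. Since $r_fi_f$ is a voltage difference, $\sum_fr_fi_fj_f=\delta_x$.

Once $k$ and $l$ are identified, $i+tj$ is a unit flow from $x$ to $o$ for every real $t$. Therefore

$$\widetilde R_x\le\sum_fr_f(1-\bar\psi_f)(i_f+tj_f)^2.$$

This also holds when $e=\{x,o\}$, because then $\widetilde R_x=0$. The term linear in $t$ is

$$2t(1-\psi_x)\delta_x-2t\sum_fr_f(\bar\psi_f-\psi_x)i_fj_f.$$

We use $2|t(\bar\psi_f-\psi_x)i_fj_f|\le\frac12(\bar\psi_f-\psi_x)^2i_f^2+2t^2j_f^2$, and bound the quadratic term by $t^2S$. This gives

$$\widetilde R_x\le R_x-\sum_fr_fi_f^2\Big\{\bar\psi_f-\tfrac12(\bar\psi_f-\psi_x)^2\Big\}+2t(1-\psi_x)\delta_x+3t^2S.\tag{S6}$$

*The gain from contraction.* By the triangle inequality, $S\le R_k+R_l\le y_k+y_l$. Hence $m_km_lS\le\mu+1/\mu\le313/156$. At $t=-(1-\psi_x)\delta_x/(3S)$, the last two terms of (S6) sum to

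$$-\frac{(1-\psi_x)^2}{3m_km_lS}\,b_x\le-\frac{16}{25}\cdot\frac{52}{313}\,b_x\le-\frac{b_x}{10}.\tag{S7}$$

*The remaining sum.* Let $h(u)=\psi_u-\frac12(\psi_u-\psi_x)^2$. By concavity, the expression in braces in (S6) is at least $\{h(u)+h(v)\}/2$ for $f=\{u,v\}$. Since $h(o)\le0$, the sum over $f$ is at least $y_x\sum_uP(x,u)h(u)$.

By (S4), $h(u)\ge\psi_x+g'(\eta_x)(\eta_u-\eta_x)$. Together with (S2), this gives

$$y_x\sum_uP(x,u)h(u)\ge y_x\psi_x-g'(\eta_x)\,b_x\ge y_x\psi_x-\frac{b_x}{10}.\tag{S8}$$

Substituting (S7) and (S8) into (S6) yields $\widetilde R_x\le R_x-y_x\psi_x$, which is (S5).

*Conclusion.* By (S5), $w\le1$. Give the merged vertex of $J/e$ the value $\max(w_k,w_l)$, which equals 1 if $o\in e$. This does not decrease any conductance. Since $\widetilde R_k=\widetilde R_l$, inequality (S5) shows that the resulting function is admissible for $J/e$. By Proposition 2,

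$$m_x^e\ge w_x\ge m_x\Big(1+\frac{\psi_x}2\Big)\ge m_x+\frac{m_x\eta_x}{26}=m_x+\frac{\partial_em_x}{13}.\qquad∎$$

### S1.6 Proof of Proposition 6

Write $\rho=\rho(A,B)$. Then $\rho^2$ is the spectral radius of $G_B^{-1}G_{BA}G_A^{-1}G_{AB}$. This matrix is a product of two matrices of regression coefficients, so it is entrywise nonnegative. By the Perron–Frobenius theorem, it has a nonnegative eigenvector $z$ for the eigenvalue $\rho^2$.

Scale $z$ so that $Z=z^\top Y_B$ has variance 1, and put $w_x=\operatorname{Cov}(Y_x,Z)$. Then

$$0<w\le1,\qquad w_x\le\rho\ \text{ for }x\in A,\qquad w_A^\top G_A^{-1}w_A=\rho^2.$$

The vector $Mw$ vanishes on $U=V\setminus B$. So the Laplacian for the conductances $J_{uv}w_uw_v$, grounded on $B$, is $\operatorname{diag}(w_U)\,M_U\operatorname{diag}(w_U)$. Moreover, in the positive semidefinite order,

$$M_U^{-1}=\operatorname{Cov}(Y_U\mid Y_B)\preceq\operatorname{Cov}(Y_U\mid Z)=G_U-w_Uw_U^\top.$$

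Let $q\in\mathbb R^U$ satisfy $q^\top w_U=1$. The current with source strengths $q_xw_x$ and sink $B$ has total strength 1. Its energy is

$$q^\top M_U^{-1}q\le q^\top G_Uq-1.$$

Taking $q$ supported at $x$ shows that the resistance from $x$ to $B$ is at most $w_x^{-2}-1$. Taking $q=G_A^{-1}w_A/\rho^2$ on $A$, and zero elsewhere, shows that the resistance between $A$ and $B$ is at most $\rho^{-2}-1$.

Now contract $A$ and $B$, and give the two new vertices the values $\rho$ and 1. No conductance decreases, so no resistance increases. Hence (6) holds at every vertex. ∎

## S2. Supplement to Section IV

Let $n=|V|$ and $N>n+1$. Write independent uniform unit vectors as $\sigma_u=X_u/\|X_u\|$, where the $X_u$ are independent standard Gaussian vectors in $\mathbb R^N$. Integrating the lengths out of the Wishart density shows that the Gram matrix $\Gamma=(\sigma_u\cdot\sigma_v)$ has density proportional to $(\det\Gamma)^{(N-n-1)/2}$ on the correlation matrices [19, Sec. 7.6].

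Under $\langle\cdot\rangle_{N,J}$, the density of $\Gamma$ is therefore proportional to

$$\exp\{(N-n-1)F(\Gamma)\}\,\exp\Big\{(n+1)\sum_{u<v}J_{uv}\Gamma_{uv}\Big\},$$

with $F$ as in (S1). The second factor does not depend on $N$, and it is bounded away from zero and infinity. The function $F$ has the unique maximizer $G(J)$. By Laplace's method, $\Gamma\to G(J)$ in probability as $N\to\infty$. The entries of $\Gamma$ are bounded, so $\langle\sigma_x\cdot\sigma_y\rangle_{N,J}\to G_{xy}(J)$. ∎
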